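\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\T}{{\mathcal T}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Initial Ideals of Normal Configurations]
{Toric Initial Ideals of Normal Configurations:\\
Failure of Cohen-Macaulayness and of Degree Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

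\begin{abstract}
Sturmfels conjectured that the toric ideal of a graded normal
configuration of dimension $d$ has a Gr\"obner basis of degree at most
$d$, and asked whether every normal toric ideal has a Cohen-Macaulay
monomial initial ideal. O'Shea and Thomas proved both statements for
$\Delta$-normal configurations. We show that both are false in general,
over every field, by constructing one explicit counterexample to the
two. We then show that no polynomial in $d$ can replace the conjectured
bound: for all large $d$ there is a graded normal configuration of
dimension $d$ for which every Gr\"obner basis has an element of degree
at least $2^{cd/\log d}$, where $c>0$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\mathbb K$. Given $\A=\{{\bf a}_1,\ldots,{\bf a}_n\}\subset
\Z^d$, the {\em toric ideal} $I_\A\subset R:=\mathbb K[x_1,\ldots,x_n]$
is generated by the binomials ${\bf x^u}-{\bf x^v}$ with
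$\sum u_i{\bf a}_i=\sum v_i{\bf a}_i$. All our configurations generate
the lattice $\Z^d$, so that $R/I_\A$ has dimension $d$. We call $d$ the
{\em dimension} of $\A$. We say that $\A$ is {\em graded} if some linear
form equals $1$ on all of $\A$, and {\em normal} if every lattice point
of $\cone(\A)$ belongs to the semigroup $\N\A$. Thus graded normal
configurations correspond to lattice polytopes with the integer
decomposition property. Initial ideals are always taken with respect to
term orders on $R$. Our general reference is \cite{stu}.

The toric ideal of a normal configuration is Cohen-Macaulay
\cite{hochster}, and in the graded case it has no minimal generators of
degree above $d$ \cite[Thm.~13.14]{stu}. Sturmfels proposed that a well
chosen term order might preserve these two properties.

\begin{question}[see {\cite[Question 1.1]{ot}}]\label{cmquestion}
Does the toric ideal of every normal configuration, or even every
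Cohen-Macaulay toric ideal, have a Cohen-Macaulay initial ideal?
\end{question}

\begin{conjecture}[{\cite[Conjecture 2.8]{etv}}]\label{degconj}
Every graded normal configuration of dimension $d$ has a term order for
which the reduced Gr\"obner basis of its toric ideal has degree at
most $d$.
\end{conjecture}

Both statements hold if $\A$ has a regular unimodular triangulation
\cite[Chapter 13]{stu}. O'Shea and Thomas \cite{ot} extended this to the
{\em $\Delta$-normal} configurations of Ho\c{s}ten and Thomas
\cite{gomory}. For these, some regular triangulation has the property
that the elements of $\A$ in each maximal cone generate all lattice
points of that cone. This class includes the normal configurations with
a simplicial cone, for which see also \cite{hhs}. Dueck, Ho\c{s}ten and
Sturmfels \cite{dhs}, who state Question~\ref{cmquestion} as a
conjecture, settled normal toric ideals of codimension two. Further
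positive cases of the question were announced by Bruns and Ho\c{s}ten
\cite{bh}.

The negative results known to us concern stronger properties. Ohsugi and
Hibi \cite{oh} found a graded normal configuration with no squarefree
initial ideal. Recently the toric ideal of the Fano matroid, which is
normal and generated by quadrics, was shown to have no quadratic
Gr\"obner basis \cite{bcllm,dfmr}.

We disprove Conjecture~\ref{degconj} and answer both parts of
Question~\ref{cmquestion} in the negative. In particular,
``$\Delta$-normal'' cannot be weakened to ``normal'' in either main
theorem of \cite{ot}.

\medskip
\noindent{\bf Theorem~\ref{explicit}.} There is a graded normal
configuration $\A$ of dimension $d=110{,}724{,}870$ such that every
initial ideal of $I_\A$ has a minimal generator of degree at least
$2^{27}>d$.

\medskip
\noindent{\bf Theorem~\ref{notcm}.} For this configuration, no initial
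ideal of $I_\A$ is Cohen-Macaulay.

\medskip
The construction has two steps. We first build a configuration with many
normal faces, arranged so that every term order behaves badly on at
least one of them. We do not require this configuration to be normal. We
then enlarge it to a graded normal configuration that still has these
faces, at a fixed cost in dimension. The enlargement is described in
Section~\ref{completions} and the faces in Section~\ref{construction}.
The two theorems are proved in Sections~\ref{degrees} and
\ref{cmsection}. None of the proofs relies on a computer, and we have
not tried to minimize the dimension.

The input to the construction is a graph, which is complete in
Theorem~\ref{explicit}. In Section~\ref{families} we use sparse graphs
to show that Conjecture~\ref{degconj} fails by a nearly exponential
margin.

\medskip
\noindent{\bf Theorem~\ref{asymptotic}.} There are constants $c,C>0$
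such that for all large $d$ there is a graded normal configuration
$\A^d\subset\Z^d$, with coordinates at most $Cd$ in absolute value, for
which every initial ideal of $I_{\A^d}$ has a minimal generator of
degree at least $2^{cd/\log d}$.

\medskip
For coordinates of this size, all reduced Gr\"obner bases of a toric
ideal have degree at most $2^{O(d\log d)}$, normal or not
(Remark~\ref{upper}). So in this range Theorem~\ref{asymptotic} is
optimal up to a factor $O(\log^2 d)$ in the exponent.

\section{Background: Weights, fibers and faces}\label{background}

The {\em fiber} of a monomial ${\bf x^u}$ is the set of monomials
${\bf x^v}$ with ${\bf x^u}-{\bf x^v}\in I_\A$. Each fiber contains
exactly one monomial outside a given initial ideal, its {\em standard}
monomial. We will replace term orders by generic weights in the usual
way.

\begin{lemma}\label{weights}
For each term order $\succ$ there is an $\omega\in\R^n$, with
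coordinates linearly independent over $\mathbb Q$, such that in every
fiber the standard monomial of $\ini_\succ(I_\A)$ is the monomial
${\bf x^u}$ of least weight $\omega\cdot{\bf u}$.
\end{lemma}

\begin{proof}
By \cite[Prop.~1.11]{stu} there is an $\omega$ for which the initial
term is the heavier term in each binomial of the reduced Gr\"obner
basis. This is an open condition, so we may take the coordinates of
$\omega$ independent. Each step in the reduction of a monomial to its
normal form then lowers the weight.
\end{proof}

A subset $\mathcal F\subseteq\A$ is a {\em face} if some linear form is
zero on $\mathcal F$ and positive on $\A\setminus\mathcal F$. If a
monomial is supported on a face, then so is its whole fiber. Hence the
variables outside a face have no influence on which monomials in the
face are standard.

To constrain all term orders at once we use the device behind the
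example of Ohsugi and Hibi \cite{oh}, namely a set of relations that sum
to zero. The following three-term variant of it will serve as an
illustration.

\begin{example}\label{example1}
Take nine variables $x_a,y_a,z_a$, where $a\in\Z/3$. Let $\B\subset\Z^7$
be the configuration whose lattice of relations is spanned by the
exponent vectors of
$$x_{a-1}x_{a+1}\,y_{a-1}z_{a+1}-x_a^2\,z_{a-1}y_{a+1},\qquad a\in\Z/3.$$
The three terms on the left have the same product as the three on the
right. So for every term order, at least one of these binomials has an
initial term that is not squarefree.
\end{example}

We also need a familiar consequence of Carath\'eodory's theorem, of the
kind that underlies the normality of large dilations of lattice
polytopes \cite{bgt}.

\begin{lemma}\label{absorb}
Let $D\subset\R^r$ be finite and nonempty. If $r\conv(D)$ is a Minkowski
summand of a polytope $Q$, then $Q+\conv(D)=Q+D$.
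\end{lemma}

\begin{proof}
A point of $(r+1)\conv(D)$ is a non-negative combination of at most
$r+1$ points of $D$ with coefficient sum $r+1$. One coefficient is at
least $1$. Thus $r\conv(D)+\conv(D)=r\conv(D)+D$. Add the complementary
summand of $Q$ to both sides.
\end{proof}

\section{Normal Completions}\label{completions}

Let $\B\subset\Z^r$ generate $\Z^r$. Suppose that $\B$ is partitioned
into nonempty {\em blocks} $\B_1,\ldots,\B_N$ and that there is a linear
map $\pi=(\pi_1,\ldots,\pi_N):\Z^r\to\Z^N$ sending every element of
$\B_i$ to the $i$-th unit vector. In other words, $\B$ is a Cayley
configuration. For $\sigma\subseteq[N]:=\{1,\ldots,N\}$ put
$\B_\sigma:=\bigcup_{i\in\sigma}\B_i$. Fix nonempty sets
$F_1,\ldots,F_M\subseteq[N]$, to be called {\em forbidden}. A set
$\sigma\subseteq[N]$ is {\em admissible} if it contains no forbidden
set.

\begin{theorem}\label{completion}
Suppose that $\cone(\B_\sigma)\cap\Z^r=\N\B_\sigma$ for every maximal
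admissible $\sigma$. Then $\B$ is contained in a graded normal
configuration $\A$ of dimension
$$d=r+\sum_{t=1}^M(|F_t|-1)$$
such that $\B_\sigma$ is a face of $\A$ for every admissible $\sigma$.
\end{theorem}

We begin by defining $\A$. Choose ${\bf p}_i\in\B_i$ and set
$$K_i:=\conv(\B_i)-{\bf p}_i,\qquad
K:=\sum_{i=1}^N\bigl(K_i+(-K_i)\bigr),\qquad k_t:=2^{M-t}r.$$
The lattice polytopes $K_i$ and $K$ lie in the kernel of $\pi$ and
contain the origin. Moreover
\begin{equation}\label{sizes}
K_1+\cdots+K_N\subseteq K\qquad\text{and}\qquad
k_t\geq 1+\sum_{t'>t}k_{t'}.
\end{equation}
Extend $\Z^r$ to $\Z^d$ by new basis vectors ${\bf e}_{t,l}$, where
$t\in[M]$ and $1\leq l<|F_t|$. Let $\A$ consist of $\B$, the vectors
${\bf e}_{t,l}$, and the sets
$$\mathcal C_t:=\Bigl\{\sum_{i\in F_t}{\bf p}_i-\sum_l{\bf e}_{t,l}
+{\bf w}\;:\;{\bf w}\in k_tK\cap\Z^r\Bigr\},\qquad t\in[M].$$

Fix a point ${\bf b}={\bf b}'+\sum\eta_{t,l}{\bf e}_{t,l}\in\Z^d$ with
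${\bf b}'\in\Z^r$, and let
${\bf b}_0:={\bf b}'-\sum_i\pi_i({\bf b}'){\bf p}_i$. A {\em plan} for
${\bf b}$ is a pair $(\alpha,\beta)\in\R^N\times\R^M$ such that
\begin{align}
&\alpha_i\geq0,\quad\beta_t\geq0,\quad\eta_{t,l}+\beta_t\geq0
&&\text{for all } i,t,l,\label{plan1}\\
&\alpha_i+\sum_{t\,:\,i\in F_t}\beta_t=\pi_i({\bf b}')
&&\text{for all } i,\label{plan2}\\
&{\bf b}_0\in\sum_i\alpha_iK_i+\Bigl(\sum_t\beta_tk_t\Bigr)K.
\label{plan3}
\end{align}
These conditions say exactly that ${\bf b}$ is a non-negative real
combination of $\A$ in which the coefficients on $\B_i$ sum to
$\alpha_i$ and those on $\mathcal C_t$ sum to $\beta_t$. The coefficient
of ${\bf e}_{t,l}$ is then $\eta_{t,l}+\beta_t$.

\begin{lemma}\label{integralplan}
Every ${\bf b}\in\cone(\A)\cap\Z^d$ has an integral plan
$(\alpha,\beta)$ in which the support of $\alpha$ is admissible.
\end{lemma}

\begin{proof}
The plans for ${\bf b}$ form a nonempty compact set. Choose one for
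which $(\beta_1,\ldots,\beta_M)$ is lexicographically largest.

Given $t\in[M]$, a set $T\subseteq\{t+1,\ldots,M\}$ and $\delta>0$,
consider the following exchange. Raise $\beta_t$ by $\delta$, lower
$\beta_{t'}$ by $\delta$ for each $t'\in T$, and adjust $\alpha$ so that
(\ref{plan2}) still holds. No $\alpha_i$ drops by more than $\delta$,
while $\sum\beta_tk_t$ grows by at least $\delta$. Since all the
polytopes contain the origin, (\ref{sizes}) shows that (\ref{plan3}) is
preserved. By our choice of plan, every exchange must therefore violate
(\ref{plan1}).

Suppose that $\beta$ is not integral. Let $t$ be the first index with
$\beta_t\notin\Z$, and let $T$ consist of all the other such indices.
For $t'\in T$ the numbers $\beta_{t'}$ and $\eta_{t',l}+\beta_{t'}$ are
not integers, and so they are positive. The exchange lowers $\alpha_i$
only if $i$ lies in $F_t$ and in no $F_{t'}$ with $t'\in T$. In that
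case $\alpha_i+\beta_t\in\Z$ by (\ref{plan2}), so $\alpha_i$ is positive
as well. Thus (\ref{plan1}) is preserved for small $\delta$, a
contradiction. Hence $\beta$ is integral, and so is $\alpha$.

If the support of $\alpha$ contained some $F_t$, the exchange with this
$t$ and $T=\emptyset$ would give the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{completion}]
Clearly $\A$ generates $\Z^d$. The linear form
$\sum_i\pi_i({\bf b}')+\sum\eta_{t,l}$ equals $1$ on $\A$, so $\A$ is
graded. Let $\sigma$ be admissible. Every $F_t$ has an element outside
$\sigma$, so the form $N\sum_{i\notin\sigma}\pi_i({\bf b}')
+\sum\eta_{t,l}$ is positive on each $\mathcal C_t$. It is also positive
on the ${\bf e}_{t,l}$ and on $\B\setminus\B_\sigma$, and it vanishes on
$\B_\sigma$. Hence $\B_\sigma$ is a face.

To prove normality, take ${\bf b}\in\cone(\A)\cap\Z^d$ and a plan as in
Lemma~\ref{integralplan}.

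{\em Case (i) $\beta=0$}: Here all $\eta_{t,l}\geq0$, and
${\bf b}'\in\cone(\B_\sigma)\cap\Z^r$ for some maximal admissible
$\sigma$. The hypothesis gives ${\bf b}\in\N\A$.

{\em Case (ii) $\beta_s\geq1$ for some $s$}: The right side of
(\ref{plan3}) is the sum of $k_sK$, of $\alpha_i$ copies of each $K_i$,
and of $\sum_t\beta_tk_t-k_s$ copies of $K$. As $k_s\geq r$, both $rK_i$
and $rK$ are Minkowski summands of $k_sK$. Applying Lemma~\ref{absorb}
repeatedly with $Q=k_sK$, we may replace each copy of $K_i$ by
$\B_i-{\bf p}_i$ and each copy of $K$ by $K\cap\Z^r$. In the resulting
expression for ${\bf b}_0$, the term in $k_sK$ is a lattice point
because all the other terms are. Now collect the lattice points of $K$
into groups of the sizes $k_t$. This writes ${\bf b}_0$ as a sum of
$\alpha_i$ points of $\B_i-{\bf p}_i$ for each $i$ and $\beta_t$ lattice
points of $k_tK$ for each $t$. By (\ref{plan2}), ${\bf b}$ is then the
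sum of $\alpha_i$ elements of each $\B_i$, $\beta_t$ elements of each
$\mathcal C_t$, and $\eta_{t,l}+\beta_t$ copies of each ${\bf e}_{t,l}$.
\end{proof}

\noindent{\bf Example~\ref{example1} continued.}
Take the blocks $\{x_0,x_1,x_2\}$ and $\{y_a,z_a\}$ for $a\in\Z/3$, and
forbid the set formed by the last three blocks. Omitting $\{y_a,z_a\}$
leaves only the $a$-th relation. The rounding argument of
Lemma~\ref{rounding} below verifies the hypothesis of
Theorem~\ref{completion}. We obtain a graded normal configuration of
dimension $9$ with no squarefree initial ideal.

\section{A Normal Configuration from a Graph}\label{construction}

Example~\ref{example1} forces a single exponent $2$ into every initial
ideal. We will place a copy of its lattice of relations at each vertex
of a graph, and couple the copies along the edges so that these
exponents multiply. The coupling is twisted by a tournament, which comes
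from a standard construction in tournament coloring (see
\cite{berger}).

\begin{lemma}\label{tournament}
There is a tournament $\T$ on $15$ vertices in which every coloring of
the vertices with three colors has a monochromatic directed triangle.
\end{lemma}

\begin{proof}
Let $\T_1$ be a directed triangle. Form $\T_{k+1}$ from a vertex $v$ and
two copies $\T',\T''$ of $\T_k$ by directing all arcs from $v$ to $\T'$,
from $\T'$ to $\T''$, and from $\T''$ to $v$. We claim that every
$k$-coloring of $\T_k$ has a monochromatic directed triangle. Color
$\T_{k+1}$ with $k+1$ colors. If the color of $v$ occurs in both copies,
there is such a triangle through $v$. Otherwise one copy has at most $k$
colors and induction applies. Take $\T:=\T_3$.
\end{proof}

For vertices $P,Q$ of $\T$ define $\epsilon(P,Q)\in\Z/3$ to be $0$ if
$P=Q$, to be $1$ if $P\to Q$, and to be $-1$ if $Q\to P$. From now on a
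{\em color} is an element of $\Z/3$. We say that color $a$ at $P$
{\em matches} color $b$ at $Q$ if $a=b+\epsilon(P,Q)$. This relation is
symmetric.

Fix $q\geq1$ and a simple graph $G=(V,E)$ with $|V|=225q$ and
$E\neq\emptyset$. Split $V$ into {\em classes} $V_P$ of size $15q$, one
for each vertex $P$ of $\T$. For $i\in V_P$ and $j\in V_Q$ put
$\epsilon(i,j):=\epsilon(P,Q)$, and define matching colors at $i$ and
$j$ accordingly.

For $j\in V$ let $\Lambda_j\cong\Z^2$ be the lattice with generators
${\bf f}_{j,a}$, $a\in\Z/3$, and the single relation
${\bf f}_{j,0}+{\bf f}_{j,1}+{\bf f}_{j,2}=0$. Put
$\Lambda:=\bigoplus_j\Lambda_j$. Define linear forms $\varphi_{j,a}$ and
$\psi_{j,a}$ on $\Lambda$, vanishing on $\Lambda_i$ for $i\neq j$, by the
table
$$\begin{array}{|c|ccc|}
\hline
 & {\bf f}_{j,a-1} & {\bf f}_{j,a} & {\bf f}_{j,a+1}\\
\hline
\varphi_{j,a} & -1 & 0 & 1\\
\psi_{j,a} & 1 & -2 & 1\\
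\hline
\end{array}$$
Then $\sum_a\varphi_{j,a}=\sum_a\psi_{j,a}=0$, and any two of the three
forms $\varphi_{j,a}$ are a basis of the lattice dual to $\Lambda_j$.
For each ordered pair $(i,j)$ of adjacent vertices and each color $b$,
define the {\em link form}
$$\rho_{i,j,b}:=\varphi_{i,\,b+\epsilon(i,j)-1}+\psi_{j,b}.$$

\begin{lemma}\label{links}
Let $i$ and $j$ be adjacent, and suppose that color $a_i$ at $i$ matches
color $a_j$ at $j$. On $t_i{\bf f}_{i,a_i}+t_j{\bf f}_{j,a_j}$ the three
forms $\rho_{i,j,b}$ take the values
$$t_i-2t_j,\qquad t_j-t_i,\qquad t_j.$$
\end{lemma}

\begin{proof}
For $b=a_j,\ a_j-1,\ a_j+1$ the index $b+\epsilon(i,j)-1$ equals
$a_i-1,\ a_i+1,\ a_i$ respectively. The values can now be read from the
table.
\end{proof}

Let $X$ be the set consisting of the $6|E|$ link forms and the $6|V|$
forms $\pm\varphi_{j,a}$. We use $X$ as a Gale diagram. That is, we let
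$$\gamma:\Lambda\to\Z^X,\qquad
\gamma({\bf z}):=(\xi({\bf z}))_{\xi\in X},$$
and we define $\B$ to be the set of images of the unit vectors in
$\Z^X/\gamma(\Lambda)$. These images are distinct, since
$\gamma({\bf z})$ has at least four nonzero entries if ${\bf z}\neq0$.
So we may identify $\B$ with $X$, and its lattice of relations is
$\gamma(\Lambda)$.

The $2|V|$ forms $\varphi_{j,0},\varphi_{j,1}$ are a basis of the dual
of $\Lambda$. Hence the remaining elements of $\B$ are a basis of
$\Z^X/\gamma(\Lambda)$, which identifies this group with $\Z^r$ for
$r=4|V|+6|E|$. The coordinates of the elements indexed by
$\varphi_{j,0}$ and $\varphi_{j,1}$ have the form
$\pm\xi({\bf f}_{j,a})$. So all coordinates in $\B$ are at most $2$ in
absolute value.

We divide $\B$ into $46$ blocks. The link forms make up one block,
labeled $*$. For each $P$ and each color $a$ there is a block
$\{\pm\varphi_{j,a}:j\in V_P\}$, labeled $(P,a)$. The forms in each
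block sum to zero. Therefore summing coordinates over blocks induces a
map $\pi:\Z^r\to\Z^{46}$ as required in Section~\ref{completions}. We
forbid the following sets of blocks:
\begin{enumerate}
\item[(F1)] $\{(P,0),(P,1),(P,2)\}$, for each $P$;
\item[(F2)] $\{(P,a-1),(P,a+1),(Q,b-1),(Q,b+1)\}$, whenever $P\neq Q$
and color $a$ at $P$ does not match color $b$ at $Q$.
\end{enumerate}
There are $15$ sets of the first kind and $6\binom{15}{2}=630$ of the
second.

We check the hypothesis of Theorem~\ref{completion} by rounding real
relations to integral ones, as in Seb\H{o}'s criterion for normality
(see \cite[Prop.~3]{dhs}). The rounding step is the classical one for
inequalities of Horn type; compare \cite{chandra}.

\begin{lemma}\label{rounding}
If $\sigma$ is a maximal admissible set of blocks, then
$\cone(\B_\sigma)\cap\Z^r=\N\B_\sigma$.
\end{lemma}

\begin{proof}
By maximality $*\in\sigma$. By (F1), for each $P$ some block $(P,a)$ is
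missing from $\sigma$. If exactly one is missing, call the vertices
$j\in V_P$ {\em live}, give them the color $a$, and write
${\bf f}_j:={\bf f}_{j,a}$. By (F2) the colors of any two live vertices
match. The table and Lemma~\ref{links} now show that each $\xi\in X$ has
the following property:
\begin{equation}\label{horn}
\text{$\xi({\bf f}_j)>0$ for at most one live $j$, and for this $j$ we
have $\xi({\bf f}_j)=1$.}
\end{equation}

Let ${\bf u}\in\Z^X$ represent a point of $\cone(\B_\sigma)$. Then there
is a ${\bf z}\in\Lambda\otimes\R$ such that ${\bf u}+\gamma({\bf z})$ is
non-negative and supported on $\B_\sigma$. In particular
$\varphi_{j,a}({\bf z})$ is an integer whenever $j\in V_P$ and
$(P,a)\notin\sigma$. It follows that
$${\bf z}={\bf z}_0+\sum_{j\text{ live}}t_j{\bf f}_j\qquad
\text{with }{\bf z}_0\in\Lambda,\ t_j\in\R.$$
Put ${\bf z}':={\bf z}_0+\sum\lfloor t_j\rfloor{\bf f}_j\in\Lambda$. The
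forms outside $\B_\sigma$ vanish on all the ${\bf f}_j$, so
${\bf u}+\gamma({\bf z}')$ is again supported on $\B_\sigma$. By
(\ref{horn}), $\xi({\bf z}-{\bf z}')<1$ for every $\xi\in X$. Thus the
entries of ${\bf u}+\gamma({\bf z}')$ are integers greater than $-1$,
and our point lies in $\N\B_\sigma$.
\end{proof}

Since $15\cdot2+630\cdot3=1920$, Theorem~\ref{completion} gives the
following.

\begin{corollary}\label{AG}
There is a graded normal configuration $\A_G\supset\B$ of dimension
$4|V|+6|E|+1920$ in which $\B_\sigma$ is a face for each admissible
$\sigma$.
\end{corollary}

\section{Degree Bounds}\label{degrees}

Fix a term order $\succ$, let $J:=\ini_\succ(I_{\A_G})$, and choose
$\omega$ as in Lemma~\ref{weights}. We view elements of $\Z^X$ as
exponent vectors supported on $\B$. The {\em cost} of
${\bf z}\in\Lambda$ is $c({\bf z}):=\omega\cdot\gamma({\bf z})$, which
is nonzero for ${\bf z}\neq0$.

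We first find a single face that contains many relations of small
positive cost and many of large negative cost. This is the purpose of
the tournament.

\begin{lemma}\label{signs}
There are distinct $P,Q$, matching colors $b$ at $P$ and $a$ at $Q$,
sets $U\subset V_P$ and $W\subset V_Q$, and a number $\theta>0$ with the
following property. Put ${\bf f}_j:={\bf f}_{j,b}$ for $j\in U$, put
${\bf f}_j:={\bf f}_{j,a}$ for $j\in W$, and let $c_j:=c({\bf f}_j)$.
Then
\begin{equation}\label{polarized}
|U|=q,\qquad|W|=3q,\qquad0<c_j\leq2\theta\ \ (j\in U),\qquad
c_j\leq-\theta\ \ (j\in W).
\end{equation}
\end{lemma}

\begin{proof}
The three costs $c({\bf f}_{j,a})$ at a vertex $j$ are nonzero and sum
to zero. If the least of them is $-\mu_j$, then $\mu_j>0$ and the
greatest lies in $(0,2\mu_j]$.

In each class $V_P$ choose $5q$ vertices whose least cost occurs at the
same color $a(P)$. Let $W(P)$ consist of $3q$ of these with the largest
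values of $\mu_j$, and let $\theta(P):=\min\{\mu_j:j\in W(P)\}$. Among
the other $2q$ there is a set $U(P)$ of $q$ vertices whose greatest cost
occurs at the same color $b(P)\neq a(P)$. These greatest costs lie in
$(0,2\theta(P)]$.

By Lemma~\ref{tournament}, the coloring $P\mapsto a(P)$ takes a constant
value $a$ on some directed triangle. Let $P$ be a vertex of this
triangle with $\theta(P)$ least. On the other two vertices
$\epsilon(P,\cdot)$ takes both values $1$ and $-1$. Since $b(P)=a\pm1$,
one of them, say $Q$, satisfies $b(P)=a+\epsilon(P,Q)$. Take $b:=b(P)$,
$U:=U(P)$, $W:=W(Q)$ and $\theta:=\theta(P)\leq\theta(Q)$.
\end{proof}

We keep the notation of Lemma~\ref{signs}. For $S\subseteq U\cup W$
write $c(S):=\sum_{j\in S}c_j$.

\begin{definition}
A {\bf doubling chain} of length $k$ is a sequence $S_1,\ldots,S_k$ of
disjoint nonempty subsets of $U\cup W$ such that:
\begin{enumerate}
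\item each $S_l$ induces a connected subgraph of $G$,
\item for $l<k$ some edge of $G$ joins $S_l$ to $S_{l+1}$, and
\item the {\bf balances}, defined by $s_0:=0$ and
$s_l:=2s_{l-1}+c(S_l)$, satisfy $s_l\geq0$ for $l<k$ and $s_k<0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{chain}
If there is a doubling chain of length $k$, then $J$ has a minimal
generator of degree at least $2^k$.
\end{lemma}

\begin{proof}
Consider
$${\bf g}:=\sum_{l=1}^k2^{k-l}\sum_{j\in S_l}{\bf f}_j,$$
whose cost is $s_k<0$. The vector $\gamma({\bf g})$ is supported on
$\B_\sigma$ for
$$\sigma:=\{*,\ (P,b-1),\ (P,b+1),\ (Q,a-1),\ (Q,a+1)\}.$$
This set is admissible because the two colors match, so $\B_\sigma$ is a
face of $\A_G$. Write $\gamma({\bf g})={\bf u}^+-{\bf u}^-$, where
${\bf u}^+,{\bf u}^-\in\N^X$ have disjoint supports. The monomial
${\bf x}^{{\bf u}^+}$ is lighter than ${\bf x}^{{\bf u}^-}$ and lies in
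the same fiber. Hence some minimal generator ${\bf x^v}$ of $J$ divides
${\bf x}^{{\bf u}^-}$.

The standard monomial in the fiber of ${\bf x^v}$ is supported on the
face $\B_\sigma$. So its exponent vector is ${\bf v}+\gamma({\bf z})$
for some ${\bf z}\in\Lambda$ with $c({\bf z})<0$. If
$\xi({\bf g})\geq0$ then $v_\xi=0$, and therefore
\begin{equation}\label{conform}
\xi({\bf g})\geq0\ \Longrightarrow\ \xi({\bf z})\geq0
\qquad\text{for all }\xi\in X.
\end{equation}

Apply (\ref{conform}) first to the forms $\pm\varphi_{j,a'}$, for all
$j$ and $a'$. This shows that ${\bf z}=\sum t_j{\bf f}_j$ with
$t_j\in\N$, where $j$ runs over $S_1\cup\cdots\cup S_k$. Next apply it
to the link forms, using Lemma~\ref{links}. If $i$ and $j$ are adjacent
and lie in the same $S_l$, the forms with values $t_j-t_i$ and $t_i-t_j$
both vanish on ${\bf g}$, so $t_i=t_j$. By connectedness, $t_j$ has a
constant value $\tau_l$ on $S_l$. If $i\in S_l$ is adjacent to
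$j\in S_{l+1}$, the form with value $t_i-2t_j$ vanishes on ${\bf g}$, so
$\tau_l\geq2\tau_{l+1}$. Summation by parts gives
$$0>c({\bf z})=\sum_{l=1}^k(s_l-2s_{l-1})\tau_l
=\sum_{l=1}^{k-1}s_l(\tau_l-2\tau_{l+1})+s_k\tau_k.$$
All terms on the right except the last are non-negative. Hence
$\tau_k\geq1$ and $\tau_1\geq2^{k-1}$.

For $j\in S_1$, two of the six forms $\pm\varphi_{j,a'}$ take the value
$-\tau_1$ on ${\bf z}$. Since ${\bf v}+\gamma({\bf z})\geq0$, the degree
of ${\bf x^v}$ is at least $2\tau_1\geq2^k$.
\end{proof}

It remains to find long doubling chains. In a complete graph this can be
done greedily, much as in long division.

\begin{lemma}\label{complete}
If $G$ is complete, there is a doubling chain of length $q$.
\end{lemma}

\begin{proof}
Only the condition on the balances needs attention. List $W$ in order of
increasing $|c_j|$. For $l=1,\ldots,q$, start $S_l$ with one unused
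vertex of $U$. Then add unused vertices of $W$, in the listed order, for
as long as $2s_{l-1}+c(S_l)$ stays non-negative.

We show by induction that at most $3l-1$ vertices of $W$ are used in the
first $l$ steps. Let $j$ be the first unused vertex of $W$ at the start
of step $l$, and put $\mu:=|c_j|\geq\theta$. Every vertex of $W$ added
in this step lowers the balance by at least $\mu$. For $l=1$ the balance
after adding the vertex of $U$ is at most $2\theta\leq2\mu$, so at most
two vertices of $W$ are added. For $l>1$ we have $s_{l-1}<\mu$, because
$j$ was not added in step $l-1$. The balance after adding the vertex of
$U$ is then less than $2\mu+2\theta\leq4\mu$, so at most three are
added.

Thus $W$ is not exhausted after step $q$. Adding its next vertex to
$S_q$ makes $s_q$ negative.
\end{proof}

\begin{theorem}\label{explicit}
There is a graded normal configuration $\A$ of dimension
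$d=110{,}724{,}870$ such that every initial ideal of $I_\A$ has a
minimal generator of degree at least $2^{27}>d$.
\end{theorem}

\begin{proof}
Let $q=27$, let $G$ be the complete graph on $6075$ vertices, and take
$\A=\A_G$. By Corollary~\ref{AG} it is graded and normal, of dimension
$$4\cdot6075+3\cdot6075\cdot6074+1920=110{,}724{,}870.$$
For any term order, Lemmas~\ref{signs}, \ref{complete} and \ref{chain}
give a minimal generator of degree at least $2^{27}=134{,}217{,}728$.
\end{proof}

Each minimal generator of an initial ideal is the initial term of an
element of any corresponding Gr\"obner basis. So
Conjecture~\ref{degconj} is false.

\section{Cohen-Macaulayness}\label{cmsection}

The two problems of Sturmfels are linked by a standard argument, which
we include for completeness.

\begin{lemma}\label{cmdegree}
Let $\A$ be graded and normal of dimension $d$. If an initial ideal $J$
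of $I_\A$ is Cohen-Macaulay, then $J$ is generated in degree at
most $d$.
\end{lemma}

\begin{proof}
The rings $R/J$ and $R/I_\A$ have the same Hilbert series. By normality
this is the Ehrhart series of the $(d-1)$-dimensional lattice polytope
$\conv(\A)$. It therefore equals $h(t)/(1-t)^d$ for a polynomial $h$ of
degree at most $d-1$ \cite[\S6.3]{cmrings}. After extending the field,
we may choose $d$ linear forms that are a regular sequence on $R/J$.
Reducing modulo these forms gives an ideal $\bar J$ in a polynomial ring
$\bar R$, and minimal generators of $J$ map to minimal generators of
$\bar J$. The Hilbert series of $\bar R/\bar J$ is $h(t)$. So $\bar J$
contains all forms of degree $d$ and has no minimal generator of larger
degree.
\end{proof}

\begin{theorem}\label{notcm}
For the graded normal configuration $\A$ of Theorem~\ref{explicit}, no
initial ideal of $I_\A$ is Cohen-Macaulay.
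\end{theorem}

\begin{proof}
Combine Theorem~\ref{explicit} with Lemma~\ref{cmdegree}.
\end{proof}

\begin{corollary}
For each $e\geq1$ there is a graded normal configuration such that
$\dim R/J-\operatorname{depth}R/J\geq e$ for every initial ideal $J$ of
its toric ideal.
\end{corollary}

\begin{proof}
Place $e$ copies of $\A$ in the $e$ summands of $(\Z^d)^e$. The union is
graded and normal. Each of its initial ideals is a sum of $e$ initial
ideals of $I_\A$ in disjoint sets of variables. Depth and dimension are
additive for such sums.
\end{proof}

\section{Families of Nearly Exponential Degree}\label{families}

Letting $q$ grow in Lemma~\ref{complete} gives degrees of order
$2^{c\sqrt d}$. The square root appears because every edge of $G$ adds
to the dimension. We now show that a linear number of edges is enough to
produce doubling chains of nearly linear length.

\subsection{Sparse graphs}
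A graph is {\em $h$-joined} if there is an edge between any two disjoint
sets of $h$ vertices. The next two lemmas are standard. The depth-first
search argument is taken from Ben-Eliezer, Krivelevich and Sudakov
\cite{bks}. Throughout this section,
$$h\geq9,\qquad q:=15h,\qquad L:=2\lceil\log_2h\rceil+1.$$
Note that $L\leq h$ and $225q=3375h$.

\begin{lemma}\label{exists}
There is an $h$-joined graph on $m=3375h$ vertices with at most
$3375^2m$ edges.
\end{lemma}

\begin{proof}
Choose $3375^2m$ edges independently and uniformly at random, discarding
repetitions. A single choice joins two given disjoint $h$-sets with
probability at least $2/3375^2$. So these sets remain unjoined with
probability at most $e^{-2m}$. There are at most $3^m<e^{2m}$ such pairs
of sets.
\end{proof}

\begin{lemma}\label{joined}
Let $Y$ be a set of vertices in an $h$-joined graph $G$.
\begin{enumerate}
\item The induced subgraph $G[Y]$ has a path with at least $|Y|-2h$
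vertices.
\item If $|Y|\geq5h$, there is a set $Y_0\subseteq Y$ of at least $h$
vertices, any two of which are connected in $G[Y]$ by a path with at
most $L$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Run a depth-first search on $G[Y]$. At all times the stack is a
path, and no edge joins a finished vertex to an unvisited one. Each step
either removes one unvisited vertex or adds one finished vertex, so at
some moment these two sets have the same size. This size is less than
$h$, and all the other vertices are on the stack.

(2) Suppose that all balls of radius $p:=\lceil\log_2h\rceil$ in $G[Y]$
have fewer than $h$ vertices. The same then holds in every induced
subgraph of $G[Y]$. Hence the balls $B_0\subseteq\cdots\subseteq B_p$
around a vertex of such a subgraph satisfy $|B_{i+1}|<2|B_i|$ for some
$i<p$. Starting from $G[Y]$ and $D=\emptyset$, repeatedly choose such a
ball $B_i$ in the current graph, add it to $D$, and delete $B_{i+1}$
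from the graph. There is never an edge between $D$ and the undeleted
vertices, and at most $2|D|$ vertices have been deleted. So we can
continue until $|D|\geq h$ for the first time. At that point $|D|<2h$,
and more than $h$ vertices are undeleted. This is impossible in an
$h$-joined graph. Therefore some ball of radius $p$ can serve as $Y_0$.
\end{proof}

\subsection{Doubling chains in sparse graphs}
The proof of Lemma~\ref{complete} visits $W$ in order of cost. In a
sparse graph we imitate this with a comb, whose teeth are attached to a
path roughly in order of cost.

\begin{lemma}\label{comb}
If $G$ is $h$-joined and the disjoint sets $U,W$ satisfy
{\rm(\ref{polarized})}, then there is a doubling chain of length at
least $5h/(7L)$.
\end{lemma}

\begin{proof}
Let $k:=\lceil4h/L\rceil$, so that $4h\leq kL\leq5h$.

(i) {\em The comb.} We have $|U|=15h$ and $|W|=45h$. By
Lemma~\ref{joined}(1), $G[U]$ has a path with $kL$ vertices, which we
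call the {\em spine}, and $G[W]$ has a path with $8kL$ vertices. Cut the
spine into consecutive intervals $I_1,\ldots,I_k$ of $L$ vertices each.
Cut the second path into $k$ subpaths of $8L$ vertices each. Number
these $W_1,\ldots,W_k$ so that the numbers $\Gamma_t:=-c(W_t)$ satisfy
$$8L\theta\leq\Gamma_1\leq\cdots\leq\Gamma_k.$$

A {\em connector} for $t$ is a path in $G[U]$ that avoids the spine, has
at most $L$ vertices, and has one end adjacent to $I_t$ and the other
adjacent to $W_t$. The two ends may coincide. Choose a maximal family of
pairwise disjoint connectors for distinct indices $t$. The set $Y$ of
vertices of $U$ outside the spine and these connectors has size at least
$15h-2kL\geq5h$. Let $Y_0\subseteq Y$ be as in Lemma~\ref{joined}(2).

If $t$ has no connector in the family, then by maximality $I_t$ or $W_t$
has no neighbor in $Y_0$. As $G$ is $h$-joined, fewer than $h$ vertices
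outside $Y_0$ have no neighbor in $Y_0$. So fewer than $h/L\leq k/4$
indices lack a connector. For each of the others, let the {\em tooth}
$T_t$ be the union of $W_t$ and its connector. It induces a connected
subgraph, and we attach it at one vertex of $I_t$ to which it is
adjacent. The teeth are disjoint from each other and from the spine.
Any $L$ vertices of $U$ cost at most $2L\theta\leq\Gamma_t/4$, and so
\begin{equation}\label{teeth}
c(I_t)\leq\tfrac14\Gamma_t\qquad\text{and}\qquad
-\Gamma_t\leq c(T_t)\leq-\tfrac34\Gamma_t.
\end{equation}

(ii) {\em The chain.} Walk along the spine from $I_1$ to $I_k$, keeping
a number $s\geq0$ and a current set. Initially $s=0$ and the set is
empty. On reaching a vertex $j$, put it in the current set and add $c_j$
to $s$. If a tooth $T_t$ is attached at $j$, there are two
possibilities.
\begin{itemize}
\item If $s+c(T_t)\geq0$, {\em absorb} the tooth: put it in the current
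set and add $c(T_t)$ to $s$.
\item Otherwise, make a {\em stop}: close the current set, double $s$,
and open a new empty set.
\end{itemize}
Suppose that $\ell\geq1$ stops are made, and let $S_1,\ldots,S_\ell$ be
the sets closed at them. Each is a nonempty subpath of the spine
together with some teeth attached to it, and consecutive subpaths are
adjacent. The balance $s_l$ is the value of $s$ just before the $l$-th
doubling, so it is non-negative. Now add to $S_\ell$ the tooth that
caused the last stop. This makes $s_\ell$ negative and produces a
doubling chain of length $\ell$.

(iii) {\em The number of stops.} While the walk is in $I_t$, put
$\Phi:=s/\Gamma_t$. This quantity starts at $0$ and is never negative.
Replacing $\Gamma_t$ by $\Gamma_{t+1}$ does not increase it. By
(\ref{teeth}), the vertices of one interval raise $\Phi$ by at most
$1/4$ in total, and an absorbed tooth lowers it by at least $3/4$. At a
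stop we have $s<-c(T_t)\leq\Gamma_t$, so the doubling raises $\Phi$ by
less than $1$. If there are $\ell\geq0$ stops, then at least
$3k/4-\ell$ teeth are absorbed. Therefore
$$\frac34\Bigl(\frac{3k}4-\ell\Bigr)\leq\frac k4+\ell,$$
which gives $\ell\geq5k/28\geq5h/(7L)$.
\end{proof}

\begin{theorem}\label{asymptotic}
There are constants $c,C>0$ such that for all large $d$ there is a
graded normal configuration $\A^d\subset\Z^d$, with coordinates at most
$Cd$ in absolute value, for which every initial ideal of $I_{\A^d}$ has
a minimal generator of degree at least $2^{cd/\log d}$.
\end{theorem}

\begin{proof}
Let $G$ be the graph of Lemma~\ref{exists}. By Corollary~\ref{AG},
$\A_G$ has dimension at most $C_0h$ for an absolute constant $C_0$. By
Lemmas~\ref{signs}, \ref{comb} and \ref{chain}, every initial ideal of
$I_{\A_G}$ has a minimal generator of degree at least $2^{5h/(7L)}$.

Given $d$, take $h:=\lfloor d/C_0\rfloor$. Obtain $\A^d$ from $\A_G$ by
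adjoining unit vectors in new coordinates until the dimension is $d$.
The result is still graded and normal. The new variables occur in no
relation, so the degree bound persists. Since $L=O(\log d)$, this bound
is at least $2^{cd/\log d}$ for a suitable $c>0$.

Finally, the coordinates in $\B$ are at most $2$ in absolute value, and
Theorem~\ref{completion} is applied with the fixed values $N=46$ and
$M=645$. Hence the points of $K$ have bounded coordinates and
$k_t\leq2^{644}d$. So the coordinates in $\A^d$ are $O(d)$.
\end{proof}

By Lemma~\ref{cmdegree}, the configurations $\A^d$ also give a negative
answer to Question~\ref{cmquestion} in every sufficiently large
dimension.

\begin{remark}\label{upper}
For any $n$ vectors spanning $\Z^d$, the elements of every reduced
Gr\"obner basis of the toric ideal have degree at most $(d+1)(n-d)D$,
where $D$ is the largest absolute value of a maximal minor
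\cite[Thm.~4.7]{stu}. If the coordinates are bounded by $Cd$, then
$n\leq(2Cd+1)^d$ and $D\leq d!\,(Cd)^d$. The degrees are then at most
$2^{O(d\log d)}$.
\end{remark}

Our methods leave two questions open. The second has a positive answer
for $\Delta$-normal configurations \cite[Thm.~4.7]{gomory}.

\begin{question}
Is there any function $f$ such that the toric ideal of every graded
normal configuration of dimension $d$ has a Gr\"obner basis of degree at
most $f(d)$?
\end{question}

\begin{question}
Does every normal toric ideal have an initial ideal without embedded
primes?
\end{question}

\begin{thebibliography}{99}

\bibitem{bcllm} S.~Backman, N.~Cheung, M.~Laso\'n, G.~Liu and
M.~Micha{\l}ek, {\em The Gr\"obner version of White's conjecture is
false}, arXiv:2606.13960 (2026).

\bibitem{bks} I.~Ben-Eliezer, M.~Krivelevich and B.~Sudakov, {\em The
size Ramsey number of a directed path}, J. Combin. Theory Ser. B
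{\bf 102} (2012), 743--755.

\bibitem{berger} E.~Berger, K.~Choromanski, M.~Chudnovsky, J.~Fox,
M.~Loebl, A.~Scott, P.~Seymour and S.~Thomass\'e, {\em Tournaments and
colouring}, J. Combin. Theory Ser. B {\bf 103} (2013), 1--20.

\bibitem{bgt} W.~Bruns, J.~Gubeladze and N.~V.~Trung, {\em Normal
polytopes, triangulations, and Koszul algebras}, J. Reine Angew. Math.
{\bf 485} (1997), 123--160.

\bibitem{cmrings} W.~Bruns and J.~Herzog, {\em Cohen-Macaulay Rings},
Cambridge University Press, 1993.

\bibitem{bh} W.~Bruns and S.~Ho\c{s}ten, {\em Cohen-Macaulayness of
initial ideals of normal toric ideals}, preliminary report, AMS meeting
abstract 1120-13-276 (2016).

\bibitem{chandra} R.~Chandrasekaran, {\em Integer programming problems
for which a simple rounding type algorithm works}, in: Progress in
Combinatorial Optimization, Academic Press, 1984, 101--106.

\bibitem{dfmr} J.~A.~De~Loera, L.~Ferroni, S.~Morales and J.~Rambau,
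{\em There are matroid toric ideals without quadratic Gr\"obner bases},
arXiv:2606.11014 (2026).

\bibitem{dhs} P.~Dueck, S.~Ho\c{s}ten and B.~Sturmfels, {\em Normal
toric ideals of low codimension}, arXiv:0801.3826 (2008).

\bibitem{hhs} M.~Hellus, L.~T.~Hoa and J.~St\"uckrad, {\em Gr\"obner
bases of simplicial toric ideals}, arXiv:0710.5347 (2007).

\bibitem{hochster} M.~Hochster, {\em Rings of invariants of tori,
Cohen-Macaulay rings generated by monomials, and polytopes}, Ann. of
Math. {\bf 96} (1972), 318--337.

\bibitem{gomory} S.~Ho\c{s}ten and R.~R.~Thomas, {\em Gomory integer
programs}, Math. Program. Ser. B {\bf 96} (2003), 271--292.

\bibitem{oh} H.~Ohsugi and T.~Hibi, {\em A normal $(0,1)$-polytope none
of whose regular triangulations is unimodular}, Discrete Comput. Geom.
{\bf 21} (1999), 201--204.

\bibitem{ot} E.~O'Shea and R.~R.~Thomas, {\em Toric initial ideals of
$\Delta$-normal configurations: Cohen-Macaulayness and degree bounds},
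J. Algebraic Combin. {\bf 21} (2005), 247--268; arXiv:math/0308109.

\bibitem{stu} B.~Sturmfels, {\em Gr\"obner Bases and Convex Polytopes},
University Lecture Series 8, American Mathematical Society, 1996.

\bibitem{etv} B.~Sturmfels, {\em Equations defining toric varieties},
in: Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62,
Part 2, American Mathematical Society, 1997, 437--449.

\end{thebibliography}

\end{document}
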